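# The exact range of Calderón–Zygmund estimates for elliptic and parabolic systems of p-Laplace type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $u_t-\operatorname{div}(\sigma|\nabla u|^{p-2}\nabla u)=\operatorname{div}F$, or its stationary version, with a measurable coefficient $1\le\sigma\le\Lambda$. For $q>\max\{1,p-1\}$ we prove that the $L^q$ gradient estimate holds if and only if
$$\Lambda<\Big|\frac q{q-p}\Big|^p\Big(\frac{q-p+1}{q-1}\Big)^{p-2}.$$
The constants are dimension-free. For $\Lambda=1$ this gives the exact extent to which Iwaniec's 1983 conjecture is true. We also find the exact threshold in the Iwaniec–Sbordone problem on very weak $p$-harmonic functions. Both results follow from an algebraic criterion for general quasilinear systems, which also gives the optimal parabolic Meyers exponent in every dimension.

## 1. Introduction

Throughout, $1<p<\infty$, $m=p-1$ and $\underline q=\max\{1,m\}$. The domain $\Omega\subset\mathbb R^n$ is bounded and smooth, and its boundary has nonnegative mean curvature; a ball is an example. We treat two cases together:

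- the *parabolic case*, where $D=\Omega\times(0,T)$ and $n\ge1$;
- the *stationary case*, where $D=\Omega$, $n\ge2$, and all terms containing $\partial_t$, $u(0)$ or $u(T)$ are omitted.

The unknown $u$ takes values in $\mathbb R^N$, and matrices carry the Euclidean inner product. The model problem is
$$u_t-\operatorname{div}(\sigma|\nabla u|^{p-2}\nabla u)=\operatorname{div}F,\qquad u|_{\partial\Omega}=0,\quad u(0)=0.\tag{1.1}$$
The basic question of nonlinear Calderón–Zygmund theory is for which $q$ one has
$$\int_D|\nabla u|^q\le C\int_D|F|^{q/m}.\tag{1.2}$$
Phan [Ph], like most of the literature, obtains such estimates for coefficients of small mean oscillation. We determine exactly what holds without that assumption, both above and below $q=p$.

### Previously known results

**Regular coefficients and $q\ge p$.** Estimates of this type are due to Iwaniec [Iw] and DiBenedetto–Manfredi [DM]. The parabolic theory is due to Acerbi–Mingione [AM]; see also [Bö, CNZ].

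**The range $q<p$.** For the $p$-Laplacian, Iwaniec [Iw] conjectured (1.2) for all $q>\underline q$. Iwaniec and Sbordone [IS] conjectured that distributional solutions of $\Delta_pu=0$ in $W^{1,q}_{\rm loc}$, $q>\underline q$, lie in $W^{1,p}_{\rm loc}$. Both statements are known for $q$ close to $p$ [IS, Le]; see [SS] for recent quantitative work. For $p\ne2$ both fail near $\underline q$, by Schikorra [Sch] and Colombo–Tione [CT] respectively. The thresholds were unknown.

**Measurable coefficients.** Estimates hold for $q$ near $p$ [Me, IS, KL]. The exact range is classical for elliptic equations with $p=n=2$ [As, PV, AFS]. Agazzi et al. [A+] recently computed the norm of the Beurling–Ahlfors transform and announced consequences for elliptic equations in all dimensions. We therefore claim no novelty for the stationary case with $p=2$.

The parabolic range was unknown even for $p=2$ and $n=1$. For $K^{-1}\le\sigma\le K$, Dong and Li [DL] proved the estimate for $|q-2|<c/K$ and disproved it at $q=2K/(K\pm1)$.

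### New results

For $q>\underline q$ put
$$\Theta_p(q)=\Big|\frac q{q-p}\Big|^p\Big(\frac{q-m}{q-1}\Big)^{p-2},\qquad\Theta_p(p)=\infty .$$

**Theorem A.** *Let $\Lambda\ge1$ and $q>\underline q$. There is a constant $C$ such that (1.2) holds for every measurable $\sigma:D\to[1,\Lambda]$, every $F\in L^{q/m}$ and every solution of (1.1) with $\nabla u\in L^q$, if and only if $\Lambda<\Theta_p(q)$.*

*These exponents form an interval $(q_-,q_+)$. On it one can take $C=C(p,q,\Lambda)$, and it suffices to assume $\nabla u\in L^s$ for some $s\ge q_-$ with $s>\underline q$.*

**Theorem B.** *Let $n\ge2$ and $\underline q<s<p$. Every distributional solution $u\in W^{1,s}_{\rm loc}$ of $\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0$ belongs to $W^{1,p}_{\rm loc}$ if and only if $\Theta_p(s)\ge1$.*

Thus for $p\neq2$ both conjectures have the same threshold, the root $q_*(p)\in(\underline q,p)$ of $\Theta_p=1$. It does not depend on $n$ or $N$. For example, $q_*(3)\approx2.09$. Direct substitution gives $q_*(p)<\frac12(p+\underline q)$, so both conjectures hold on the upper half of their range. Also $p-q_*(p)\to\frac12$ as $p\to\infty$.

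To state the general result, write $Z=(E,B)\in\mathbb R^{N\times n}\times\mathbb R^{N\times n}$ and
$$\rho(Z)=|E|+|B|^{1/m},\qquad a\circ Z=(aE,a^mB).$$
For $s>\underline q$, an **$s$-pair** is a field $Z=(\nabla u,B)$ on $D$ with
$$\rho(Z)\in L^s(D),\qquad u(t)\in W^{1,s}_0(\Omega),\qquad u_t=\operatorname{div}B,\qquad u(0)=0.$$
In the parabolic case the last two conditions mean that $u(t)=\operatorname{div}\int_0^tB$ in distributions for a.e. $t$. Solutions of (1.1) are understood in this sense.

A **structure set** is a closed set $\mathcal G\supsetneq\{0\}$ that is invariant under the dilations $a\circ$ and on which $E\cdot B\ge c_{\mathcal G}\rho^p$ with $c_{\mathcal G}>0$. Put
$$d(Z)=\min_{Z'\in\mathcal G}\rho(Z-Z').$$
Suppose $u_t-\operatorname{div}\mathbb A(x,t,u,\nabla u)=\operatorname{div}F$ and $(\xi,\mathbb A(x,t,u,\xi))\in\mathcal G$. Then $Z=(\nabla u,\mathbb A+F)$ satisfies $d(Z)\le|F|^{1/m}$. No continuity or monotonicity of $\mathbb A$ is needed.

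For $q>\underline q$, $q\ne p$ and $\gamma>0$, let $\pm$ be the sign of $q-p$ and set
$$R_{q,\gamma}(Z)=\frac{E\cdot B}{|q-p|}+\frac\gamma q-\Big|\frac{\gamma E}{q-1}\pm\frac B{q-m}\Big|.\tag{1.3}$$
Let $I$ be the set of those $q$ for which $R_{q,\gamma}>0$ on $\mathcal G$ for some $\gamma$. Put $q_-=\inf I$ and $q_+=\sup I$.

The function $R_{q,\gamma}$ tends to $\infty$ at infinity in $\mathcal G$, locally uniformly in $(q,\gamma)$, so $I$ is open. By Young's inequality, $I$ contains a punctured neighbourhood of $p$.

**Theorem C.** *Let $\mathcal G$ be a structure set, and let $Z$ be an $s$-pair with $s\ge q_-$.*

*(a) If $q_-<q<q_+$, then $\int_D\rho(Z)^q\le C(p,q,\mathcal G)\int_Dd(Z)^q$.*

*(b) If $d(Z)\in L^r$ for some $r>q_+$, then $\rho(Z)$ belongs to weak $L^{q_+}$.*

*(c) Let $N=1$ and let $\mathcal G$ be invariant under the diagonal action of $O(n)$. Then the estimate in (a) fails at each endpoint $q_\pm$ that lies in $(\underline q,\infty)$.*

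**Corollary D (the parabolic Meyers exponent).** *Let $p=2$, $K>1$ and*
$$\mathcal G=\{|E|^2+|B|^2\le(K+K^{-1})E\cdot B\}.$$
*This covers all symmetric coefficients $K^{-1}\le A(x,t,u)\le K$. Then $q_\pm=2K/(K\mp1)$. Moreover, every local solution of the homogeneous system with $u,\nabla u\in L^{q_-}_{\rm loc}$ has $\nabla u$ locally in weak $L^{q_+}$.*

Section 5 adds unbounded skew-symmetric coefficients, as in [Ph]. We do not address existence or uniqueness for $q<p$. For $p\ne2$ our parabolic estimates are global only.

### Method

The proof uses a truncation built from a vector-valued obstacle problem. Obstacle decompositions were recently used for dimension-free weak type bounds on Riesz transforms (Ouyang, Spector and Stockdale; see the account in [Ou]). A different, scalar, truncation is the key step in [A+].

One truncation gives an inequality for the Burkholder–Šverák integrand studied in [A+]. The main new idea is to chain many truncations, each acting on a different linear combination of gradient and flux. The counterexamples use Faraco's staircase laminates [Fa], as in [AFS, CT, KMSX].

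## 2. Truncation

An **energy pair** is a field $Z=(\nabla u,B)\in L^2(D)$ with $u(t)\in H_0^1(\Omega)$ and $u_t=\operatorname{div}B$. Its initial value is arbitrary. The energy identity, with norms in $L^2(\Omega)$, reads
$$\int_DE\cdot B=\tfrac12\|u(0)\|^2-\tfrac12\|u(T)\|^2.\tag{2.1}$$

Let $\mathcal L=-\Delta$ act row by row on
$$\mathcal D=\{V\in H^2(\Omega;\mathbb R^{N\times n}):\ V_{\rm tan}=0\text{ and }\operatorname{div}V=0\text{ on }\partial\Omega\}.$$
This is the Hodge Laplacian with relative boundary conditions. It is a regular elliptic boundary problem, and $\mathcal L$ is self-adjoint and nonnegative [Ta, Ch. 5, §9].

Let $\mathbf n$ be the outer normal and $\mathcal H=\operatorname{div}_{\partial\Omega}\mathbf n\ge0$. On $\partial\Omega$ each row of $V\in\mathcal D$ has the form $V^i=v^i\mathbf n$, so
$$0=\operatorname{div}V^i=\partial_{\mathbf n}V^i\cdot\mathbf n+\mathcal Hv^i .$$
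Let $G$ be smooth, convex and radial, with $\nabla G(V)=g(|V|)V$. If $D^2G$ or $V$ is bounded, integration by parts gives the Kato inequality
$$\int_\Omega\mathcal LV\cdot\nabla G(V)=\int_\Omega\sum_iD^2G(V)[\partial_iV,\partial_iV]+\int_{\partial\Omega}\mathcal H\,g(|V|)|V|^2\ge0.\tag{2.2}$$
Taking $G=|V|^2$ shows that $\mathcal L$ is injective when $n\ge2$.

**Lemma 1.** *Let $Z$ be an energy pair, let $\alpha,\beta,r>0$, and put $X=\alpha E-\beta B$. There are an energy pair $Z'=(\nabla u',B')$ with $u'(0)=u(0)$ and a measurable set $O\subset D$ such that:*

1. *$Z'=Z$ and $|X|\le r$ a.e. outside $O$;*
2. *$|\alpha E'-\beta B'|=r$ a.e. in $O$;*
3. *$\int_O|X|\ge r|O|$.*

*Proof.* The operator $H=\beta\partial_t+\alpha\mathcal L$ is an isomorphism from
$$\mathcal W=\{V\in H^1(0,T;L^2)\cap L^2(0,T;\mathcal D):V(0)=0\}$$
onto $L^2(D)$. In the stationary case take $\mathcal W=\mathcal D$. The embedding $\mathcal W\subset L^2(D)$ is compact.

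Let $G_\varepsilon(V)=(|V|^2+\varepsilon^2)^{1/2}$. Since $|\nabla G_\varepsilon|\le1$, Schauder's theorem gives solutions of
$$HV_\varepsilon+r\nabla G_\varepsilon(V_\varepsilon)=X$$
that are bounded in $\mathcal W$ uniformly in $\varepsilon$. A subsequence converges to some $V$, weakly in $\mathcal W$ and a.e. Put $O=\{V\neq0\}$. Then
$$HV+\mu=X,\qquad|\mu|\le r,\qquad\mu=rV/|V|\ \text{ on }O.$$

Define
$$u'=u+\operatorname{div}V,\qquad B'=B+V_t+\frac\alpha\beta(\nabla\operatorname{div}V-\Delta V).$$
Then $u'(t)\in H^1_0$, $u'(0)=u(0)$ and $u'_t=\operatorname{div}B'$. Also $\alpha E'-\beta B'=X-HV=\mu$. The derivatives $V_t$, $\nabla V$ and $\nabla^2V$ vanish a.e. on $\{V=0\}$. This proves (1) and (2).

By (2.2) and $V(0)=0$, we have $\int_DHV\cdot\nabla G_\varepsilon(V)\ge0$. Letting $\varepsilon\to0$ gives $\int_O(X-\mu)\cdot V/|V|\ge0$, which implies (3). ∎

**Lemma 2.** *Every $s$-pair is a limit in $L^s\times L^{s/m}$ of bounded $s$-pairs.*

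*Proof.* The operator $e^{-\varepsilon\mathcal L}$ has a kernel that is smooth up to the boundary. By (2.2) it is a contraction on each $L^r$, $1<r<\infty$. By interpolation and density, the semigroup is strongly continuous on these spaces.

If $\phi$ is a Dirichlet eigenfunction of $-\Delta$, then $\nabla\phi$ is an eigenfield of $\mathcal L$ with the same eigenvalue. Hence $e^{-\varepsilon\mathcal L}\nabla=\nabla e^{\varepsilon\Delta_{\rm Dir}}$ on $H^1_0$, and by density on $W_0^{1,s}$. Testing the equation with these eigenfunctions shows that $(e^{-\varepsilon\mathcal L}E,e^{-\varepsilon\mathcal L}B)$ is an $s$-pair.

In the parabolic case, extend this pair by zero to $t<0$ and mollify in time with a kernel supported in $t>0$. ∎

## 3. Chaining the truncations

Fix $q>\underline q$ with $q\ne p$, and $\gamma>0$. Let $h\in(1,2)$ be close to $1$, depending on $p$ and $q$. For $x\neq0$ put
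$$[x]=\frac{1-h^{-x}}{\log h},$$
so that $[x]\to x$ as $h\to1$. Given $a_1>0$, define for $j\ge1$
$$a_j=h^{j-1}a_1,\qquad b_j=\gamma a_j^m,\qquad w_j=a_j^{q-p}\log h,$$
$$k_j=\frac{a_j^{q-p}}{[q-p]},\qquad\alpha_j=\frac{\gamma a_j^{q-1}}{[q-1]},\qquad\beta_j=\frac{a_j^{q-m}}{[q-m]},\qquad c_j=\frac{\gamma a_j^q}{[q]}.$$
These are chosen so that for $j\ge2$
$$(k_j,\alpha_j,\beta_j,c_j)-(k_{j-1},\alpha_{j-1},\beta_{j-1},c_{j-1})=w_j\,(1,b_j,a_j,a_jb_j).\tag{3.1}$$
For $j\ge1$ set
$$X_j=\alpha_jE-\beta_jB,\qquad Q_j(Z)=k_jE\cdot B+|X_j|-c_j.$$
Finally put
$$k_0=k_1-\frac{\alpha_1\beta_1}{c_1},\qquad Q_0=k_0E\cdot B,\qquad r_1=2c_1,\qquad r_j=\alpha_ja_j+\beta_jb_j\quad(j\ge2).$$
The sequence $k_0,k_1,\dots$ is increasing. As $h\to1$,
$$k_0a_1^{p-q}\to\frac m{(q-p)(q-1)(q-m)}.\tag{3.2}$$

The next lemma makes the truncations at different levels compatible.

**Lemma 3.** *Let $l\ge1$. If $|X_l|\le r_l$ and $Q_l(Z)<Q_{l-1}(Z)$, then*
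$$|X_j|<r_j\ \text{ for all }j\ge l,\qquad\text{and}\qquad\rho(Z)\le C(p,q,\gamma)\,a_l.$$

*Proof.* **The case $l=1$.** With $Y=\alpha_1E+\beta_1B$ we have
$$4c_1(Q_1-Q_0)=|Y|^2-(2c_1-|X_1|)^2 .$$
So the hypotheses give $|X_1|+|Y|<2c_1$. In particular $|X_1|<r_1$. Since $[\,\cdot\,]$ is increasing, we also get $|E|<c_1/\alpha_1<a_1$ and $|B|<c_1/\beta_1<b_1$. The remaining claims follow.

**The case $l\ge2$.** Put
$$Y_1=\alpha_{l-1}E,\qquad Y_2=-\beta_{l-1}B,\qquad A_1=\alpha_{l-1}a_l,\qquad A_2=\beta_{l-1}b_l .$$
Write $X_{l-1}=Y_1+Y_2=xe$ with $x\ge0$ and $|e|=1$. By (3.1) and $|X_l|\ge X_l\cdot e$,
$$0>Q_l-Q_{l-1}\ge w_l(E-a_le)\cdot(B+b_le).$$
Hence
$$(Y_1-A_1e)\cdot(Y_2-A_2e)>0.\tag{3.3}$$
Each factor in (3.3) therefore has positive inner product with the sum of the two factors, which is $(x-A_1-A_2)e$. In particular $x\ne A_1+A_2$. If $x>A_1+A_2$, then $E\cdot e>a_l$ and $-B\cdot e>b_l$. This gives $X_l\cdot e>r_l$, a contradiction. Thus
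$$x<A_1+A_2 .$$

Inequality (3.3) says that $Y_1$ lies in the ball having the segment from $(x-A_2)e$ to $A_1e$ as a diameter. The symmetric statement holds for $Y_2$. Hence
$$|Y_1|\le\max\{A_1,A_2-x\},\qquad|Y_2|\le\max\{A_2,A_1-x\}.\tag{3.4}$$

The ratios $\pi_1=\alpha_ja_j/r_j$ and $\pi_2=\beta_jb_j/r_j$ do not depend on $j\ge2$. They sum to $1$ and have limits in $(0,1)$ as $h\to1$. We have $A_2/A_1=h^{m-1}\pi_2/\pi_1$, so (3.4) gives $\rho(Z)\le Ca_l$.

Now fix $j\ge l$ and put $\kappa_1=\alpha_j/\alpha_{l-1}$ and $\kappa_2=\beta_j/\beta_{l-1}$. Then $X_j=\kappa_1Y_1+\kappa_2Y_2$ and $\kappa_iA_i\le\pi_ir_j$. For $h$ close to $1$ it follows that
$$\kappa_1A_1+\kappa_2A_2\le r_j,\qquad\kappa_1A_2\le h^{m-1}\pi_2r_j<r_j,\qquad\kappa_2A_1\le h^{1-m}\pi_1r_j<r_j .$$
By symmetry we may assume $\kappa_1\ge\kappa_2$. Then
$$|X_j|=|\kappa_2xe+(\kappa_1-\kappa_2)Y_1|\le\kappa_2x+(\kappa_1-\kappa_2)\max\{A_1,A_2-x\}.$$
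If the maximum is $A_1$, the right side is less than $\kappa_1A_1+\kappa_2A_2$. Otherwise it is at most $\kappa_1A_2$. In both cases $|X_j|<r_j$. ∎

Define $W_0=Q_0$ and, recursively,
$$W_j(Z)=\begin{cases}W_{j-1}(Z)&\text{if }|X_j|\le r_j\text{ and }W_{j-1}(Z)>Q_j(Z),\\ Q_j(Z)&\text{otherwise.}\end{cases}$$
Thus $W_j\ge Q_j$ everywhere, and $W_j\ge W_{j-1}$ where $|X_j|\le r_j$.

Suppose the first alternative holds at step $j$. Let $l<j$ be the last step at which the second alternative held, with $l=0$ if there is none. Then the hypotheses of Lemma 3 hold with index $l+1$. Hence
$$W_j(Z)=Q_l(Z),\qquad\rho(Z)\le Ca_{l+1},\qquad|X_j|<r_j.\tag{3.5}$$
The last inequality shows that
$$W_{j-1}\le Q_j\quad\text{wherever }|X_j|=r_j.\tag{3.6}$$

**Proposition 4.** *For every energy pair and every $j\ge0$,*
$$\int_DW_j(Z)\ge\frac{k_0}2\|u(0)\|^2-\frac{k_j}2\|u(T)\|^2 .$$

*Proof.* For $j=0$ this is (2.1). For $j\ge1$, apply Lemma 1 with $(\alpha_j,\beta_j,r_j)$.

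Outside $O$ we have $W_j(Z)\ge W_{j-1}(Z)=W_{j-1}(Z')$. In $O$ we have $W_j(Z)\ge Q_j(Z)$, and $Q_j(Z')\ge W_{j-1}(Z')$ by (3.6). Therefore
$$\begin{aligned}\int_D\big(W_j(Z)-W_{j-1}(Z')\big)&\ge\int_O\big(Q_j(Z)-Q_j(Z')\big)\\&=k_j\int_D(E\cdot B-E'\cdot B')+\int_O(|X_j|-r_j)\\&\ge\frac{k_j}2\big(\|u'(T)\|^2-\|u(T)\|^2\big).\end{aligned}$$
Apply the inductive hypothesis to $Z'$, and use $u'(0)=u(0)$ and $k_j\ge k_{j-1}$. ∎

## 4. The estimates

Write $\rho=\rho(Z)$ and $d=d(Z)$, and note that $d\le\rho$. Put
$$\theta=\min\{1,m\},\qquad\vartheta=(d/\rho)^\theta,\qquad\Phi_\lambda(t)=\min\{t^q,\lambda^{q-p}t^p\},$$
with $\vartheta=0$ at $Z=0$. The function $\vartheta$ is dilation invariant.

**Proposition 5.** *Suppose $\kappa:=\inf_{\mathcal G}R_{q,\gamma}\ge0$. Then for every $\min\{p,q\}$-pair and every $\lambda>0$,*
$$\int_U\Phi_\lambda(\rho)\le C\int_D\vartheta\,\Phi_\lambda(\rho).\tag{4.1}$$
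*If $\kappa>0$, then $U=D$. If $\kappa=0$, then $U=\{\rho<\varepsilon_0\lambda\}$ for $q<p$, and $U=\{\rho>C_0\lambda\}$ for $q>p$. The positive constants $C,C_0,\varepsilon_0$ depend only on $p,q,\gamma,c_{\mathcal G},\kappa$.*

*Proof.* The integrand on the right is continuous in $Z$ and at most $C_\lambda\rho^{\min\{p,q\}}$. The integrand on the left, including the indicator of $U$, is lower semicontinuous in $Z$. By Lemma 2 and Fatou's lemma, we may assume that $Z$ is bounded.

*Step 1: applying Proposition 4.*

- If $q<p$, take $a_1=\lambda$ and choose $J$ with $a_J\ge\sup\rho$. Since $u(0)=0$ and $k_J<0$, the function $W=W_J(E,B)$ has $\int_DW\ge0$.
- If $q>p$, choose $a_1$ and $J$ with $a_J=\lambda$ and $a_1\le h-1$. The time-reversed field $(E,-B)(x,T-t)$ is an energy pair with final value $0$, and $k_0>0$ by (3.2). So $W=W_J(E,-B)$ has $\int_DW\ge0$.

Let $R^h$ denote (1.3) with $q-p$, $q$, $q-1$, $q-m$ replaced by their brackets. By (3.5), for any sufficiently large $C_0$, one of the following holds at each point:

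1. $W=-|k_0|E\cdot B$ and $\rho\le C_0a_1$;
2. $W=-a^qR^h(a^{-1}\circ Z)$ and $\rho\le C_0a$, for some $a\in\{a_1,\dots,a_J\}$;
3. $q>p$, $W=-\lambda^qR^h(\lambda^{-1}\circ Z)$ and $\rho>C_0\lambda$.

*Step 2: pointwise bounds.* A point $Z'\in\mathcal G$ with $\rho(Z-Z')=d$ satisfies $|E-E'|\le\vartheta\rho$ and $|B-B'|\le\vartheta\rho^m$. It follows that
$$E\cdot B\ge(c-C\vartheta)\rho^p.\tag{4.2}$$
Fix $C_0$ large and $\varepsilon_0$ small, independently of $h$. Then
$$R^h(Z)\ge\begin{cases}c&\text{if }\rho\le\varepsilon_0,\\ \kappa-C\vartheta-o(1)&\text{if }\rho\le C_0,\\ (c-C\vartheta)\rho^p&\text{if }\rho\ge C_0,\end{cases}\tag{4.3}$$
where $o(1)\to0$ uniformly as $h\to1$. The first line follows from $R^h(0)=\gamma/[q]$, the second from comparison with $Z'$, and the third from (4.2).

We claim that
$$W\le\big(C\vartheta+o(1)-c\mathbf 1_U\big)\Phi_\lambda(\rho)+C(h-1)^q.\tag{4.4}$$

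- In case 1 with $q<p$, use (4.2) and $|k_0|\rho^p\simeq\Phi_\lambda(\rho)$.
- In case 1 with $q>p$, both $|W|$ and $\Phi_\lambda(\rho)$ are at most $Ca_1^q$.
- In case 3, use the third line of (4.3).
- In case 2 with $\rho\le\varepsilon_0a$, we have $W\le-ca^q\le-c\Phi_\lambda(\rho)$.
- In case 2 with $\rho>\varepsilon_0a$, we have $\Phi_\lambda(\rho)\simeq\Phi_\lambda(a)=a^q$. Hence $W\le(C\vartheta+o(1)-c\kappa)\Phi_\lambda(\rho)$. If $\kappa=0$, this case does not occur on $U$, because $a\ge\lambda$ when $q<p$ and $a\le\lambda$ when $q>p$.

This proves (4.4). Integrate it and let $h\to1$. ∎

**Proof of Theorem C(a).** We may assume $d\in L^q$.

First apply Proposition 5 with an exponent $q_0\in I$, to a $\min\{p,q_0\}$-pair. The part of the right side of (4.1) where $C\vartheta\le\frac12$ can be absorbed. Elsewhere $\rho\le C'd$. Hence
$$\int_D\min\{\rho^{q_0},\lambda^{q_0-p}\rho^p\}\le C\int_D\min\{d^{q_0},\lambda^{q_0-p}d^p\}.\tag{4.5}$$
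If $q$ lies strictly between $q_0$ and $p$, multiply by $\lambda^{q-q_0-1}$ and integrate over $\lambda>0$. This gives $\int\rho^q\le C\int d^q$. If $q_0<q=p$, multiply by $\lambda^{p-q_0}$ and let $\lambda\to\infty$ instead.

Suppose $s>q_-$. For $q\le p$, choose $q_0\in I$ below $\min\{s,q\}$. For $q>p$, the case just treated shows that $Z$ is a $p$-pair, and we then choose $q_0\in I$ above $q$. Once $\rho\in L^q$ is known, we can repeat the argument with $s=q$, so the constant does not depend on $s$.

To treat $s=q_-$, we need the following fact:
$$\text{if }q'\in\{q_-,q_+\}\cap(\underline q,\infty),\text{ then }R_{q',\gamma}\ge0\text{ on }\mathcal G\text{ for some }\gamma>0.\tag{4.6}$$
To see this, take $q_i\in I$ tending to $q'$, with associated parameters $\gamma_i$. If a subsequence of $\gamma_i$ tended to $0$, we would get $|B|\le CE\cdot B$ on $\mathcal G$. If one tended to $\infty$, we would get $|E|\le C$ on $\mathcal G$. Both contradict dilation invariance, so a limit point of $\gamma_i$ satisfies (4.6).

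Now let $s=q_-$ and use (4.1) with exponent $s$. For small $\varepsilon>0$ we have $\Phi_\lambda(t)\le\lambda^{-\varepsilon}t^{s+\varepsilon}$. Therefore
$$\int_{\{\rho<\varepsilon_0\lambda\}}\rho^p\le C\lambda^{p-s-\varepsilon}\int_Dd^\theta\rho^{s+\varepsilon-\theta}.$$
For small $\varepsilon$ the last integral is finite by Hölder's inequality, because $d\in L^q$ with $q>s$. Summing over dyadic $\lambda$ gives $\rho\in L^{s+\varepsilon/2}$. We are back in the case $s>q_-$. ∎

**Proof of Theorem C(b).** By (a), $\rho\in L^q$ for all $q<q_+$. By (4.6), (4.1) and Hölder's inequality,
$$\lambda^{q_+}|\{\rho>C_0\lambda\}|\le C\int_Dd^\theta\rho^{q_+-\theta}<\infty.\qquad∎$$

**Proposition 6 (local version).** *Assume either the stationary case or $p=2$. Let $u_t=\operatorname{div}B$ in an open set, and put $Z=(\nabla u,B)$. Suppose that $u,\rho(Z)\in L^s_{\rm loc}$ with $s\ge q_-$ and $s>\underline q$, and that $d(Z)\in L^q_{\rm loc}$.*

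*If $q<q_+$, then $\rho(Z)\in L^q_{\rm loc}$. If $q>q_+$, then $\rho(Z)$ is locally in weak $L^{q_+}$.*

*Proof.* Let $D$ be a small ball or cylinder. Let $0\le\eta\in C_c^\infty(D)$ be a cutoff with $\eta^m$ Lipschitz, and put $\chi=\frac{n+2}{n+1}$.

In the stationary case, solve $\Delta z=B\nabla(\eta^m)$ with zero boundary values, and set
$$\tilde Z=\big(\nabla(\eta u),\ \eta^mB-\nabla z\big).$$
In the parabolic case, put $f=\eta_tu-B\nabla\eta$. Solve $z_t-\Delta z=f$ with zero initial and boundary values, and set
$$\tilde Z=\big(\nabla(\eta u-z),\ \eta B-\nabla z\big).$$
In both cases $\tilde Z$ is an $s$-pair. Linear regularity theory and Sobolev embedding give $\nabla z\in L^{\chi s/m}$.

We also have $u\in L^{\chi s}_{\rm loc}$. In the stationary case this is Sobolev embedding. In the parabolic case it follows from
$$(\partial_t-\Delta)(\eta u)=\operatorname{div}(\eta B-\nabla(\eta u))+f$$
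and Young's inequality, since the heat kernel and its gradient lie in $L^r(\mathbb R^n\times(0,T))$ for $1\le r<\chi$.

Hence $\rho(\tilde Z-\eta\circ Z)\in L^{\chi s}$, and so $d(\tilde Z)\in L^{\min\{q,\chi s\}}$. Apply Theorem C(a) or (b) to $\tilde Z$, and repeat with the improved exponent. Finitely many steps suffice. ∎

## 5. Computing the exponents

### The model equation

Let $\mathcal G_\Lambda=\{(E,\sigma|E|^{p-2}E):1\le\sigma\le\Lambda\}$. Fix $\sigma$ and write $x=|E|$ and $y=\sigma x^m$. If $q<p$, then $R_{q,\gamma}=\min\{f_1,f_2\}$. If $q>p$, then $R_{q,\gamma}=f_3$. Here
$$f_{1,2}=\frac{xy}{p-q}+\frac\gamma q\mp\Big(\frac{\gamma x}{q-1}-\frac y{q-m}\Big),\qquad f_3=\frac{xy}{q-p}+\frac\gamma q-\frac{\gamma x}{q-1}-\frac y{q-m},$$
with the upper sign for $f_1$.

Each $f_i$ is positive for small and for large $x$. So it is positive everywhere if and only if it is positive at the critical points of $x^{-q}f_i$. For $i=1,2,3$, the expression $x^{q+1}(x^{-q}f_i)'$ equals respectively
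$$(x-1)(y+\gamma),\qquad(x+1)(y-\gamma),\qquad-(x-1)(y-\gamma).$$
The critical points are $x=1$ for $f_1$ and $f_3$, and $x=\tau:=(\gamma/\sigma)^{1/m}$ for $f_2$ and $f_3$. The values of $f_i$ at these two points are
$$\frac{\sigma\gamma_0-\gamma}{q(q-1)}\qquad\text{and}\qquad\frac{\gamma m(\tau-\tau_0)}{|q-p|(q-1)},$$
where
$$\gamma_0=\frac{q(q-1)}{|q-p|(q-m)},\qquad\tau_0=\frac{|q-p|(q-1)}{q(q-m)}.\tag{5.1}$$
Thus $R_{q,\gamma}>0$ on $\mathcal G_\Lambda$ if and only if $\Lambda\tau_0^m<\gamma<\gamma_0$. Since $\gamma_0/\tau_0^m=\Theta_p(q)$, we obtain
$$I=\{q\ne p:\ \Lambda<\Theta_p(q)\}.$$

Next,
$$(\log\Theta_p)'=\frac{p^2}{q(p-q)}+\frac{(p-2)^2}{(q-1)(q-m)},\qquad(q-1)(q-m)=q(q-p)+m.$$
So on $(\underline q,p)$ the function $\Theta_p$ increases to $\infty$, starting from $0$ (from $1$ if $p=2$). On $(p,\infty)$ it decreases from $\infty$ to $1$. Hence $I\cup\{p\}=(q_-,q_+)$.

For $\mathcal G_\Lambda$, the numbers $\gamma$, $\kappa$ and $c_{\mathcal G}$ do not depend on $n$ or $N$. Theorem C(a) and Proposition 6 now give the positive assertions of Theorems A and B.

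### Proof of Corollary D

With $k=\frac{K-1}{K+1}$, the structure set is $\{|B-E|\le k|B+E|\}$. On it,
$$4E\cdot B\ge(1-k^2)|E+B|^2\ge(k^{-2}-1)|E-B|^2.$$
By the arithmetic–geometric mean inequality, $R_{q,1}(Z)>0$ whenever
$$4E\cdot B>|1-(q-1)^{-2}|\,|E\pm B|^2.$$
This holds on $\mathcal G\setminus\{0\}$ if $k<q-1<1/k$, that is, if $\frac{2K}{K+1}<q<\frac{2K}{K-1}$.

Conversely, $\mathcal G$ contains all pairs $(E,\sigma E)$ with $K^{-1}\le\sigma\le K$. Multiplying $B$ and $\gamma$ by $K$, we see that $q\in I$ forces $K^2<\Theta_2(q)$. This is the same interval. The last assertion is Proposition 6. ∎

### Singular coefficients

Consider the scalar equations $u_t-\operatorname{div}\mathbb A(x,t,u,\nabla u)=\operatorname{div}F$ of [Ph]. There, for every $\varepsilon>0$,
$$|\mathbb A(x,t,u,\xi)-(A+S)\xi|\le\varepsilon|\xi|+C_\varepsilon ,$$
where $A(x,t)$ is symmetric with $K^{-1}\le A\le K$, and $S\in L^\infty_t\mathrm{BMO}_x(\mathbb R^n)$ is skew-symmetric.

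**Corollary 7.** *Let $2<q<2K/(K-1)$, and let $A$ be merely measurable. There is $\delta=\delta(n,K,q)>0$ such that, if $\|S\|_{L^\infty\mathrm{BMO}}\le\delta$, every solution $u\in L^2(0,T;H^1_0)$ with $u(0)=0$ satisfies*
$$\int_D|\nabla u|^q\le C\int_D(1+|F|^q).$$

*Proof.* Let $\Pi$ be the projection onto gradient fields on $\mathbb R^n$. By [CLMS] and $\mathcal H^1$–BMO duality, the operator $\mathcal T=\Pi S\Pi$ has norm at most $C_{n,r}\delta$ on each $L^r$, $1<r<\infty$. Marcinkiewicz interpolation gives
$$\int\Phi_\lambda(|\mathcal TE|)\le C\delta^2\int\Phi_\lambda(|E|)$$
uniformly in $\lambda$.

Extend $u$ by zero outside $\Omega$. Then $B=\mathbb A-SE+\mathcal TE+F$ defines a $2$-pair. For the structure set of Corollary D,
$$d\le\varepsilon|E|+C_\varepsilon+|\mathcal TE|+|F| .$$
Insert this in (4.5) with $q_0=q$, absorb the small terms, and let $\lambda\to\infty$. ∎

## 6. Sharpness

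It suffices to treat $N=1$. Let $\mathcal V=\{(E,B):E\cdot B=0\}$. A **laminate** is a probability measure obtained from a Dirac mass by finitely many splittings. Each splitting replaces an atom by two atoms with the same total mass and barycentre, whose difference lies in $\mathcal V$.

Every laminate with barycentre $0$ is the limit of the distributions of a uniformly bounded sequence of pairs in $C_c^\infty(D)$. We recall the standard construction. Let $(E,B)\in\mathcal V$, let $\eta$ be a cutoff, let $\psi$ be smooth and periodic, and let $\ell$ be large.

- If $E\ne0$, choose a skew matrix $M$ with $ME=B$. Put $\Psi=\ell^{-2}\eta\,\psi(\ell E\cdot x)E/|E|^2$. Take $u=\operatorname{div}\Psi$ with flux $\Psi_t+M\nabla u$.
- If $E=0$ in the parabolic case, put $\Psi=\ell^{-1}\eta\,\psi'(\ell t)B$. Take $u=\operatorname{div}\Psi$ with flux $\Psi_t$.
- If $E=0$ in the stationary case, choose $0\neq\xi\perp B$ and a skew matrix $M$ with $M\xi=B$. Take $u=0$ with flux $M\nabla(\ell^{-1}\eta\,\psi'(\ell\xi\cdot x))$.

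In each case the pair equals $\eta\,\psi''(\cdot)\,(E,B)+O(1/\ell)$. Letting $\psi''$ approximate a two-valued function of mean zero realizes one splitting. One then repeats the construction on the open sets where the leading term is constant.

**Lemma 8.** *Let $Z_0=(e,ge)$ with $|e|=1$ and $g\ne0$. Suppose finitely many points $Z_i\in\mathcal G$ and weights $t_i>0$ satisfy*
$$Z_i-Z_0\in\mathcal V,\qquad\sum_it_i(Z_0-Z_i)=(e,mge).$$
*Put $q=\sum t_i$. Let $f\ge0$ be continuous, vanish on $\mathcal G$, and satisfy $f(a\circ Z)=a^qf(Z)$. Then no estimate $\int|E|^q\le C\int f(Z)$ holds for all pairs in $C_c^\infty(D)$.*

*Proof.* Start at $z=Z_0$. For each $i$ in turn, split $z$ into two points. The first is $z+\varepsilon t_i(Z_0-Z_i)$, with weight $(1+\varepsilon t_i)^{-1}$. The second is $z-(Z_0-Z_i)=Z_i+O(\varepsilon)$. Continue from the first point.

One round leaves mass $1-q\varepsilon+O(\varepsilon^2)$ at $T_\varepsilon Z_0$, where
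$$T_\varepsilon(E,B)=((1+\varepsilon)E,(1+m\varepsilon)B).$$
The map $T_\varepsilon$ preserves $\mathcal V$, so we can repeat the round, transformed by powers of $T_\varepsilon$. Perform $\lfloor\varepsilon^{-1}\log L\rfloor$ rounds and let $\varepsilon\to0$. The resulting laminates have uniformly bounded supports and converge to
$$\nu_L=L^{-q}\delta_{L\circ Z_0}+\sum_it_i\int_1^L\delta_{a\circ Z_i}\,\frac{da}{a^{q+1}}.$$
Since $Z_0\notin\mathcal V$, each $Z_i$ is nonzero, and hence $E_i\ne0$. Therefore $\int|E|^q\,d\nu_L\ge c\log L$, while $\int f\,d\nu_L=f(Z_0)$.

Finally, $Z_0$ is an atom of the laminate with mass $\frac14$ at each of the four points $(\pm e,\pm ge)$, whose barycentre is $0$. Insert the construction at this atom and let $L\to\infty$. ∎

### Necessity in Theorem A

With $\tau=(\gamma/\Lambda)^{1/m}$, take
$$Z_0=(e,\pm\gamma e),\qquad Z_1=(e,e),\qquad Z_2=\pm(\tau e,\gamma e).$$
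Lemma 8 applies with
$$q=\phi_\pm(\gamma):=t_1+t_2,\qquad t_1=\frac{m\gamma}{\gamma\mp1},\qquad t_2=\frac1{1\mp\tau}.$$
The upper sign requires $1<\gamma<\Lambda$. The lower sign allows every $\gamma>0$.

Suppose $q=q_\pm\in(\underline q,\infty)$, so that $\Lambda=\Theta_p(q)$. Choose $\gamma=\gamma_0$ from (5.1). Then $\tau=\tau_0$, and
$$t_1=\frac{q(q-1)}{2q-p},\qquad t_2=\frac{q(q-m)}{2q-p},\qquad\phi_\pm(\gamma_0)=q_\pm.\tag{6.1}$$
Moreover, $\phi_+\to\infty$ as $\gamma\downarrow1$, while $\phi_-$ has limits $1$ and $m$ at $0$ and $\infty$. So every $q\in(\underline q,q_-]\cup[q_+,\infty)$ is a value of $\phi_-$ or $\phi_+$.

Apply Lemma 8 with
$$f(Z)=\min_{1\le\sigma\le\Lambda}\big|B-\sigma|E|^{p-2}E\big|^{q/m}.$$
With a measurable minimizing $\sigma$, each pair in $C_c^\infty(D)$ solves (1.1) with $|F|^{q/m}=f(Z)$. Hence (1.2) fails. ∎

### Proof of Theorem C(c)

Let $q=q_\pm$, take $\gamma$ from (4.6), and put $g=\pm\gamma$. Fix a unit vector $e$ and define
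$$P(Z)=\pm\Big(\frac{E\cdot B}{q-p}+\frac gq-\frac{gE\cdot e}{q-1}-\frac{B\cdot e}{q-m}\Big).$$
By isotropy, $\min_{\mathcal G}P=\min_{\mathcal G}R_{q,\gamma}$, and this holds for every value of $\gamma$. Since $I$ is open, $q\notin I$. So $P\ge0$ on $\mathcal G$, and its zero set $\Sigma\subset\mathcal G$ is compact and nonempty.

The derivative $\partial_\gamma P=\frac1q-\frac{E\cdot e}{q-1}$ cannot have one strict sign on $\Sigma$. Otherwise a small change of $\gamma$ would make $P$ positive on $\mathcal G$. Hence there is a finitely supported probability measure $\mu$ on $\Sigma$ whose barycentre satisfies $\bar E\cdot e=(q-1)/q$. Symmetrizing $\mu$ under the orthogonal map $2e\otimes e-\mathrm{Id}$, we may assume that $\bar E$ and $\bar B$ are parallel to $e$.

For $Z\in\Sigma$, minimality along the dilation orbit gives
$$0=\frac d{da}\Big|_{a=1}a^{-q}P(a\circ Z)=\mp(E-e)\cdot(B-ge).$$
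Thus $Z-Z_0\in\mathcal V$, where $Z_0=(e,ge)$. Averaging this identity and the identity $P=0$ against $\mu$ gives
$$\overline{E\cdot B}=\bar B\cdot e-\frac gq,\qquad\frac{\overline{E\cdot B}}{q-p}=\frac{\bar B\cdot e}{q-m}.$$
Hence $\bar B=g(q-m)e/q$, and so $q(Z_0-\bar Z)=(e,mge)$. Apply Lemma 8 with $t_i=q\mu(\{Z_i\})$ and $f=d^q$. ∎

### Necessity in Theorem B

Let $\mathcal G=\mathcal G_1$ and $\underline q<s<q_-$. It suffices to treat $n=2$, since dummy variables can be added. Writing $B=\nabla^\perp v$ identifies pairs with gradients of maps $(u,v)$, and identifies $\mathcal V$ with the matrices of rank at most one.

We use the following standard fact; see [KMSX]. Let a laminate, a bounded open set with null boundary, and $\varepsilon>0$ be given. Then there is a piecewise affine map whose boundary values are those of any prescribed affine map with gradient equal to the barycentre. Its gradient is bounded independently of $\varepsilon$. It equals each atom exactly on a fraction of the set that is within $\varepsilon$ of the weight of that atom.

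**Claim.** For every $Z$ and $\varepsilon>0$ there is a laminate $\nu$ with barycentre $Z$ such that
$$\int\rho^s\,d\nu\le C\rho(Z)^s,\qquad\int_{\mathcal G^c}(1+\rho^s)\,d\nu<\varepsilon,$$
where $C=C(p,s)$.

*Proof of the claim.* If $E\ne0$, write $B=B^\parallel+B^\perp$ relative to $E$. Split $Z$ into $(E,2B^\parallel)$ and $(E,2B^\perp)$. Split the latter into $(2E,0)$ and $(0,4B^\perp)$. This reduces the claim to collinear pairs $(xe,ye)$, which we write as $(x,y)$.

By (6.1), we can choose $\gamma$ with $\phi_-(\gamma)=q_-$. Put $\tau=\gamma^{1/m}$. Every point $(x,y)$ lies on a horizontal or vertical segment joining $\mathcal G$ to the curve $y=-\gamma|x|^{p-2}x$, and $\rho$ at the endpoints is at most $C\rho(x,y)$. Replacing $e$ by $-e$ if necessary, it remains to treat the points $(a,-\gamma a^m)$ with $a>0$.

For these we use a geometric version of the staircase in [CT].

1. Split $(a,-\gamma a^m)$ into $(a,a^m)\in\mathcal G$ and $(a,-\gamma h^ma^m)$.
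2. Split the latter into $(-\tau ha,-\gamma h^ma^m)\in\mathcal G$ and $(ha,-\gamma(ha)^m)$.

The last point has the original form, with $ha$ in place of $a$. As $h\to1$, its weight is
$$\frac{1+\gamma}{1+\gamma h^m}\cdot\frac{1+\tau h}{h+\tau h}=h^{-q_-+o(1)}.$$
Fix $h>1$ so that this weight is less than $h^{-s}$. Iterating sufficiently many times and summing a geometric series proves the claim.

Now take a piecewise affine map on the unit square that vanishes on the boundary and whose pair $Z^0$ equals $(e,e)$ on a set of positive measure. It is obtained from the laminate supported on the four points $(\pm e,\pm e)$.

Given $Z^j$, modify the map on each affine piece where $Z^j\notin\mathcal G$, using the claim. Choosing the errors small enough, we obtain
$$\int_{\{Z^{j+1}\notin\mathcal G\}}\big(1+\rho(Z^{j+1})^s\big)\le2^{-j},\qquad\int\rho(Z^{j+1}-Z^j)^s\le C\int_{\{Z^j\notin\mathcal G\}}\rho(Z^j)^s.$$
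The maps therefore converge in $W_0^{1,s}\times W_0^{1,s/m}$. The limiting pair lies in $\mathcal G$ a.e., and it still equals $(e,e)$ on a set of positive measure.

Extending by zero gives a nonzero, compactly supported $u\in W^{1,s}(\mathbb R^2)$ with $\Delta_pu=0$ in distributions. If $u$ belonged to $W^{1,p}_{\rm loc}$, testing the equation with $u$ would give $u=0$. ∎

## References

- [A+] A. Agazzi et al., *Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling–Ahlfors transform*, arXiv:2609.28311.
- [AM] E. Acerbi, G. Mingione, *Gradient estimates for a class of parabolic systems*, Duke Math. J. 136 (2007).
- [As] K. Astala, *Area distortion of quasiconformal mappings*, Acta Math. 173 (1994).
- [AFS] K. Astala, D. Faraco, L. Székelyhidi, *Convex integration and the $L^p$ theory of elliptic equations*, Ann. Sc. Norm. Super. Pisa 7 (2008).
- [Bö] V. Bögelein, *Global Calderón–Zygmund theory for nonlinear parabolic systems*, arXiv:1310.2752.
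- [CNZ] K. Chen, Q.-H. Nguyen, N. Zhao, *Global Calderón–Zygmund theory for parabolic $p$-Laplacian system: the case $1<p\le 2n/(n+2)$*, arXiv:2109.02595.
- [CLMS] R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, *Compensated compactness and Hardy spaces*, J. Math. Pures Appl. 72 (1993).
- [CT] M. Colombo, R. Tione, *Non-classical solutions of the $p$-Laplace equation*, arXiv:2201.07484.
- [DM] E. DiBenedetto, J. Manfredi, *On the higher integrability of the gradient of weak solutions of certain degenerate elliptic systems*, Amer. J. Math. 115 (1993).
- [DL] H. Dong, Z. Li, *On one-space dimensional parabolic equations with measurable coefficients*, arXiv:2609.25568.
- [Fa] D. Faraco, *Milton's conjecture on the regularity of solutions to isotropic equations*, Ann. Inst. H. Poincaré C 20 (2003).
- [Iw] T. Iwaniec, *Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators*, Studia Math. 75 (1983).
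- [IS] T. Iwaniec, C. Sbordone, *Weak minima of variational integrals*, J. Reine Angew. Math. 454 (1994).
- [KL] J. Kinnunen, J. Lewis, *Higher integrability for parabolic systems of $p$-Laplacian type*, Duke Math. J. 102 (2000); *Very weak solutions of parabolic systems of $p$-Laplacian type*, Ark. Mat. 40 (2002).
- [KMSX] B. Kleiner, S. Müller, L. Székelyhidi, X. Xie, *Rigidity of Euclidean product structure: breakdown for low Sobolev exponents*, Commun. Pure Appl. Anal. 23 (2024).
- [Le] J. Lewis, *On very weak solutions of certain elliptic systems*, Comm. Partial Differential Equations 18 (1993).
- [Me] N. Meyers, *An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations*, Ann. Sc. Norm. Super. Pisa 17 (1963).
- [Ou] E. M. Ouhabaz, *Weak type $(1,1)$ estimates for Riesz transforms of elliptic operators and magnetic Schrödinger operators*, arXiv:2610.19469.
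- [PV] S. Petermichl, A. Volberg, *Heating of the Ahlfors–Beurling operator*, Duke Math. J. 112 (2002).
- [Ph] T. Phan, *Regularity gradient estimates for weak solutions of singular quasi-linear parabolic equations*, arXiv preprint, March 2017.
- [Sch] A. Schikorra, *Failure of $L^r$-Calderón–Zygmund estimates for the $p$-Laplace equation for small $r$*, arXiv:2408.03546.
- [SS] S. Schiffer, A. Sharif, *Very weak solutions of nonlinear elliptic systems with Orlicz growth*, arXiv:2611.27385.
- [Ta] M. Taylor, *Partial Differential Equations I*, Springer.
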